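\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\G}{\mathbb{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hh}{\hat h}
\newcommand{\Log}{\operatorname{Log}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Bremner's conjecture with polynomial bounds]{Bremner's conjecture with polynomial dependence on the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harrison--Mudgal--Schmidt bounded by $C^{1+r}$ the length of an arithmetic progression, a geometric progression or a run of consecutive squares in either coordinate of the rational points of an elliptic curve of rank $r$. We improve this to $O(r\log r)$ for geometric progressions and to $O(r)$ for the other patterns, with effective absolute constants.

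We also prove a bound polynomial in the rank for progressions in the image of any finite rank subgroup of a complex elliptic curve, under any correspondence with a $1$-dimensional algebraic group that is not a coset. For geometric progressions with rational ratio this bound is again $O(r\log r)$, which is optimal up to the logarithm.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The group law of an elliptic curve has little to do with the addition and multiplication of its coordinates. Points whose coordinates follow an additive or multiplicative pattern should therefore be close to independent, as Bremner \cite{Br} observed for arithmetic progressions. Taken literally, this suggests that the length of such a pattern is at most linear in the rank. Harrison--Mudgal--Schmidt \cite[Theorem 1.1]{HMS} proved the exponential bound $C^{1+r}$ for three kinds of pattern, in either coordinate. Our first result comes within a logarithm of the linear bound in all of these cases.

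\begin{theorem}\label{thmQ}
There is an effectively computable absolute constant $C$ for which the following holds. Let $E$ be an elliptic curve $y^2=x^3+ax+b$ with $a,b\in\Q$, and let $r$ be the rank of $E(\Q)$. Let $A$ be contained in the set of $x$-coordinates, or in the set of $y$-coordinates, of $E(\Q)$. If $A$ is an arithmetic progression, or the set of squares of the terms of a rational arithmetic progression, then
\[ |A|\le C(r+1). \]
If $A$ is a geometric progression, then
\[ |A|\le C(r+1)\log(r+2). \]
\end{theorem}

The first general bound for arithmetic progressions is due to Garcia-Fritz--Pasten \cite{GFP1}. Their constant depended on the $j$-invariant, and the uniform Mordell--Lang theorem \cite{GGK} removes this dependence, see \cite{GFP2}. Other patterns are treated in \cite{HMS,GFP3}, and other kinds of additive structure by Choi \cite{Ch1,Ch2}. All of these bounds are exponential in the rank.

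We now turn to the general setting of \cite[Corollary 2.2]{HMS}. Let $H$ be $\G_a$, $\G_m$ or an elliptic curve, written additively. A \emph{progression of length $N$ and step $w$} in $H$ is a set $\{u+iw:1\le i\le N\}$ with $N$ distinct elements. A \emph{correspondence} between $E$ and $H$ is an irreducible curve $\cC\subseteq E\times H$ dominating both factors. Its \emph{degree} is the sum of the degrees of the two projections. For $\Gamma\subseteq E(\C)$, we write $\cC(\Gamma)$ for the projection of $\cC\cap(\Gamma\times H)$ to $H$. The bound given in \cite{HMS} under the hypotheses of the next theorem is $N\le D(d)^{1+r}$.

\begin{theorem}\label{thmC}
Let $E$ be an elliptic curve over $\C$. Let $\cC$ be a correspondence of degree at most $d$ between $E$ and $H$ which is not a translate of an algebraic subgroup. Let $\Gamma\subseteq E(\C)$ be a subgroup of finite rank $r$, and put $\varrho=r+2$. Suppose that $\cC(\Gamma)$ contains a progression of length $N$ and step $w$.
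\begin{enumerate}
\item If $H=\G_a$, then $N\le\varrho^{C(d)}$, where $C(d)$ depends only on $d$.
\item If $H=\G_m$, then $N\ll_d\varrho^2\log\varrho$.
\item If $H$ is an elliptic curve, then $N\ll_d\varrho^{3/2}\log\varrho$.
\item If $H=\G_m$ and $w\in\Q$, or if $w$ has finite order, then $N\ll_d\varrho\log\varrho$.
\item If $H=\G_a$, if $E$, $\cC$ and the terms of the progression are defined over a number field $K$, and if $\Gamma\subseteq E(K)$, then $N\ll_{d,[K:\Q]}\varrho$.
\end{enumerate}
\end{theorem}

Any $r$ points in the image of $\cC$ lie in $\cC(\Gamma)$ for some $\Gamma$ of rank at most $r$. Hence part (4) is optimal up to the logarithm. The best statement one could hope for is $N\ll_d r+1$ in all cases, and we do not prove this. In particular, our exponent in part (1) grows with $d$. We also do not treat the case of \cite[Corollary 2.2]{HMS} in which $E$ is replaced by $\G_m$.

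Over a fixed number field one expects a bound independent of $r$, since this follows from the Bombieri--Lang conjecture by \cite{CHM}. A proof of that conjecture was recently announced, without details, see \cite[\S1.4]{Tu}. We make no use of it. By the previous paragraph, no bound independent of $r$ can hold in parts (1)--(4).

Our proofs avoid Mordell--Lang altogether. The first step is to show that a sum of $k$ of our points has height about $k$ times the height of one point, rather than $k^2$ times, up to an error coming from the progression. This near-orthogonality is in the spirit of Mumford \cite{Mu}; gap principles were applied to Bremner's problem in \cite{Ch1}. It gives parts (2) and (3), and in the other cases it shows that $\cC$ has small height. Part (5) then follows from a determinant argument of Bombieri--Pila type \cite{BoP}.

For geometric progressions with rational ratio we count subset sums in two ways, a strategy used in sum-product theory by Konyagin \cite{Ko}. Expansions on $p$-adic annuli, as in work of Stoll \cite{St}, show that there are exponentially many sums and that they cluster. The local height method of Hindry--Silverman \cite{HS} and Baker--Petsche \cite{BaP} turns the clustering into an upper bound $N^{O(\varrho)}$.

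Part (1) needs another idea. The field of definition may have enormous degree, and only one point in each fibre of $\cC\to H$ need lie in $\Gamma$. At each place above a suitable prime we record the branches of $\cC$ on which our points lie. The $p$-adic elliptic logarithm shows that the indicator vectors of these branches span a space of dimension polynomial in $r$. Hermite--Pad\'e approximation and the product formula show that the dimension is at least a power of $N$.

\subsection*{Outline}
Some consequences of Theorem \ref{thmC} are stated in \S\ref{apps}, and \S\ref{setup} collects what we need about correspondences and heights. We bound the height of $\cC$ in \S\ref{sums}. Geometric and arithmetic progressions occupy \S\ref{geom} and \S\ref{arith}. The proofs are assembled in \S\ref{proofs}.

\subsection*{Notation}
Implied constants depend only on $d$ unless we say otherwise. We write $h$ for the absolute logarithmic Weil height, with $h(\infty)=0$. The height of a polynomial $F$ is the projective height of its coefficients, and $|F|_v$ is their largest absolute value. A sum $\sum_v$ runs over the places of a sufficiently large number field $K$, with weights $[K_v:\Q_v]/[K:\Q]$. We put $\epsilon_v=1$ for archimedean $v$ and $\epsilon_v=0$ otherwise.

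\section{Further applications}\label{apps}

\subsection{Generalised Bremner}
The patterns of Theorem \ref{thmQ} remain polynomially bounded in arbitrary groups of finite rank. So do the M\"obius orbits for which an exponential bound was proved in \cite{GFP3}.

\begin{corollary}\label{corpatterns}
Let $f$ be a non-constant rational function of degree at most $d$ on a complex elliptic curve $E$, and let $\Gamma\subseteq E(\C)$ have rank $r$. Let $A\subseteq f(\Gamma)$ be an arithmetic progression, a geometric progression, the set of squares of the terms of an arithmetic progression, or a set of consecutive iterates of a point under a M\"obius transformation. Then $|A|\le(r+2)^{O_d(1)}$.
\end{corollary}

\subsection{Generalised progressions}
The next bound improves \cite[Corollary 2.2]{HMS} for elliptic curves when $k$ is small compared with $r/\log r$.

\begin{corollary}\label{corgap}
Let $\cC$ and $\Gamma$ be as in Theorem \ref{thmC}. A proper generalised arithmetic progression of rank $k$ in $\cC(\Gamma)$ has at most $(r+2)^{O_d(k)}$ elements.
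\end{corollary}

\section{Setup}\label{setup}

\subsection{Correspondences}
Until \S\ref{proofs} we keep the hypotheses of Theorem \ref{thmC}, and we assume that $N$ is large in terms of $d$. Choose $P_i\in\Gamma$ with $(P_i,u+iw)\in\cC$ for $1\le i\le N$.

We may assume that everything is defined over $\Qb$. Indeed, spread the data out over a finitely generated $\Qb$-algebra and specialise at a general closed point. The curve $\cC$ remains irreducible with the same projection degrees, the terms $u+iw$ remain distinct, and all linear relations between the $P_i$ persist. If $H$ is elliptic, then $\cC$ fails to be a coset exactly when its self-intersection is positive, and this persists too. In the other cases no correspondence is a coset.

If $H=\G_a$, we may also assume that $\cC+(P,0)\ne\cC$ for all $P\ne0$. To arrange this, divide $E$ by the group of those $P$ for which equality holds. This group has order at most $d$, and the degree of $\cC$ does not increase.

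Let $X$ be the smooth projective model of $\cC$, which has genus $O(1)$. Let $\pi:X\to E$ and $\varphi:X\to\overline H$ be the projections, where $\overline H$ is $\mathbb P^1$ or $H$. Choose $Q_i\in X$ above $(P_i,u+iw)$.

Put $h_E=\max\{1,h(j_E)\}$. Fix a model $y^2=x^3+ax+b$ of $E$ with $a,b\in\Q(j_E)$ of height $O(h_E)$. The canonical height satisfies $\hh(P)=\frac12h(x(P))+O(h_E)$. If $H$ is elliptic, we do the same for $H$. Otherwise we put $h_H=0$. Let $\omega_E=dx/y$, let $\omega_H$ be $dt$, $dt/t$ or $dx/y$ in the three cases, and set
\[ \psi=\pi^*\omega_E/\varphi^*\omega_H\in\Qb(X). \]

\begin{lemma}\label{psi}
The function $\psi$ is non-constant of degree $O(1)$. Its poles are ramification points of $\varphi$ lying above $H$. If $H=\G_a$, then $\Qb(X)=\Qb(\varphi,\psi)$.
\end{lemma}

\begin{proof}
The form $\pi^*\omega_E$ is non-zero and regular, while $\varphi^*\omega_H$ has a pole at each point above $\overline H\setminus H$. So $\psi$ vanishes at those points, and its poles are among the $O(1)$ zeros of $\varphi^*\omega_H$. If $\psi$ were constant, then $H$ would be elliptic and $\cC$ would be a coset. For the last claim, view the local branches of $\cC$ as maps from a disc in $\C$ to $E$. If two distinct branches had the same derivative, they would differ by a constant $P\ne0$, and then $\cC+(P,0)=\cC$.
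\end{proof}

\subsection{Heights}

\begin{lemma}\label{interp}
Let $f_1,f_2\in\Qb(X)$ be non-constant of degree at most $D$, and let $B\ge1$. Suppose that both are finite and of height at most $B$ at more than $2D^2$ points of $X$. Then the irreducible polynomial $G$ with $G(f_1,f_2)=0$ has height $O_D(B)$, and $h(f_2(Q))\ll_D h(f_1(Q))+B$ for all $Q\in X(\Qb)$.
\end{lemma}

\begin{proof}
The partial degrees of $G$ are at most $D$. A polynomial whose partial degrees do not exceed those of $G$ gives a function of degree at most $2D^2$ on $X$. If this vanishes at the given points, the polynomial is a scalar multiple of $G$. Cramer's rule now bounds $h(G)$. The bihomogenisation of $G$ does not vanish identically on any fibre, so the usual bound for the roots of a polynomial gives the second claim.
\end{proof}

We use the following case of the gap principle of Gao--Ge--K\"uhne \cite[Theorem 1.2]{GGK}. It is our only ineffective input, and it is not needed for Theorem \ref{thmQ}.

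\begin{theorem}\label{gap}
For every $D$ there are $c,c'>0$ such that the following holds. Let $E_1,E_2$ be elliptic curves over $\Qb$, and let $Z\subset E_1\times E_2$ be an irreducible curve of degree at most $D$ which is not a coset. Then at most $c'$ points $(P,P')\in Z(\Qb)$ satisfy $\hh(P)+\hh(P')\le c(h_{E_1}+h_{E_2})$.
\end{theorem}

\subsection{Local theory}
Over $\C_p$, an elliptic curve $E$ either has good reduction or is a Tate curve $\C_p^*/q^\Z$. Its formal group $E^1\subset E(\C_p)$ is identified with the open unit disc by a parameter $\zeta$. In the first case $\zeta=-x/y$ on a smooth model. In the second case $1+\zeta$ is the Tate coordinate. Put $\|P\|=|\zeta(P)|$ for $P\in E^1$, and $\|P\|=1$ otherwise. Then $\|P\pm P'\|\le\max\{\|P\|,\|P'\|\}$. On $E^1$ we have $\|P-P'\|=|\zeta(P)-\zeta(P')|$, and $\omega_E/d\zeta$ has constant absolute value.

We include punctured open discs among open annuli. A \emph{small series} on an open disc or annulus with coordinate $Z$ is an analytic function $g=\sum_{k\neq0}g_kZ^k$ with $|g|<1$ everywhere. Every unit has the form $cZ^e(1+g)$ with $g$ small, and $e=0$ on a disc \cite[\S2]{BPR}.

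\begin{lemma}\label{lift}
Let $f$ be an analytic map from an open disc or annulus $U$ to $E$ over $\C_p$. If $E$ has good reduction, then $f(U)$ lies in one coset of $E^1$. If $E$ is a Tate curve, then $f$ lifts to a unit on $U$.
\end{lemma}

\begin{proof}
This is standard, see \cite[\S4.5]{Be}. In the first case, no point of $U^{\rm an}$ maps to the point of genus one, by L\"uroth's theorem. The components of the complement of that point are the residue discs. In the second case, $U^{\rm an}$ is simply connected.
\end{proof}

Now let $E$ be defined over $\Qb$, and write $\hh=\sum_v\lambda_v$ on $E\setminus\{0\}$, with $\lambda_v$ the N\'eron functions. At a place of potentially good reduction put $J_v=0$ and $\alpha_v=0$. At any other place write $E(\C_v)=\C_v^*/q_v^\Z$, with $|q_v|\le e^{-\pi\sqrt3}$ if $v$ is archimedean. Put $J_v=-\log|q_v|_v$ and $\alpha_v(z)=\log|z|_v/\log|q_v|_v\in\R/\Z$. In all cases $J_v=\log^+|j_E|_v+O(\epsilon_v)$. Let $\mathbf B_1,\mathbf B_2$ be the periodic Bernoulli functions, and let $\langle\alpha\rangle$ be the distance from $\alpha$ to $0$ in $\R/\Z$. The explicit formulae in \cite[VI.3, VI.4]{Si} give
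\begin{equation}\label{neron}
\lambda_v(P)=\tfrac12J_v\mathbf B_2(\alpha_v(P))+\iota_v(P).
\end{equation}
Here $\iota_v(P)=-\log\|P\|_v$ for finite $v$. For every $v$ we have $\iota_v\ge-O(\epsilon_v)$, and $\iota_v(P)=O(\epsilon_v)$ whenever $J_v\langle\alpha_v(P)\rangle>\epsilon_v$.

\begin{lemma}\label{energy}
Let $S\subset E(\Qb)$ have $s$ elements. Summing over ordered pairs in $S$, we have
\[ \sum_{P\ne P'}\hh(P-P')\ge\sum_{v\nmid\infty}\sum_{P\ne P'}\log\frac1{\|P-P'\|_v}-O\big(s(h_E+\log s)\big). \]
\end{lemma}

\begin{proof}
The Fourier coefficients of $\mathbf B_2$ are non-negative. So at a finite place the first term of \eqref{neron} contributes at least $-sJ_v/12$. At an archimedean place, Elkies' inequality in its uniform form gives $\sum_{P\neq P'}\lambda_v(P-P')\ge-O(s(J_v+\log s))$, see \cite{BaP}.
\end{proof}

\section{Heights of sums}\label{sums}

The aim of this section is to prove Proposition \ref{small}, which bounds the height of $\cC$ relative to a short stretch of the progression.

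Let $M\le N/2$ be large in terms of $d$, and let $a\in\{0,N-M\}$. We call the indices $a+1,\dots,a+M$ a \emph{window}. Translate $\cC$ by $-(u+aw)$ in $H$ and shift the indices by $a$, so that $\varphi(Q_i)=iw$. If $H=\G_a$, rescale so that $w=1$. Put $t=x\circ\varphi$ if $H$ is elliptic, and $t=\varphi$ otherwise. The degree $n$ of $t$ satisfies $2\le n\le2d$, and $t_i=t(Q_i)$ is finite for $1\le i\le M$.

Next translate $\cC$ in $E$ so that the divisor $\pi_*(t)_\infty$ sums to zero, where $(t)_\infty$ is the polar divisor. We continue to write $P_i=\pi(Q_i)$. These points now generate a group of rank at most $r+1$. Translations do not change $\psi$.

If $H=\G_a$, put $\tau=\log M$. Otherwise put $\tau=M^\kappa\theta$, where $(\kappa,\theta)=(1,h(w))$ for $\G_m$ and $(\kappa,\theta)=(2,\hh(w))$ for elliptic $H$. Then $h(t_i)\ll\tau+h_H$ for $1\le i\le M$. Define
\[ T=h_E+h_H+\tau+\max_{1\le i\le M}\hh(P_i). \]
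Lemma \ref{interp}, applied to $t$ and $x\circ\pi$, gives
\begin{equation}\label{compare}
\hh(\pi(Q))\ll h(t(Q))+T\qquad(Q\in X(\Qb)).
\end{equation}

We need a plane model of $X$. There is a generator $\xi_0$ of $\Qb(X)$ over $\Qb(t)$, of degree $O(1)$, which has height $O(T)$ at all but $O(1)$ of $Q_1,\dots,Q_M$. If $H\ne\G_a$, take a suitable combination, with bounded integer coefficients, of the coordinates on $E$ and $H$. If $H=\G_a$, take $\xi_0=\psi$. Its values are controlled because $\psi=-G_t/(yG_x)$, where $G(t,x)=0$ is the relation just used, of height $O(T)$.

Apply Lemma \ref{interp} to $t$ and $\xi_0$, and scale their relation so that one coefficient is $1$. Let $\ell(t)$ be its leading coefficient as a polynomial in $\xi_0$, and put $\xi=\ell(t)\xi_0$. Then
\[ F(t,\xi)=0, \]
where $F\in\Qb[t,Y]$ is irreducible, monic of degree $n$ in $Y$, and of degree $O(1)$ in $t$. All coefficients of $F$ and $\ell$ have height $O(T)$.

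\begin{lemma}\label{upper}
Put $\Theta=T+M$ if $H=\G_a$, and $\Theta=T\log M+M\tau$ otherwise. If $I\subseteq\{1,\dots,M\}$ has $4^Ln-1$ elements for some integer $L\geq 0$, then
\[ \hh\Big(\sum_{i\in I}P_i\Big)\ll M\Theta. \]
\end{lemma}

\begin{proof}
Let $m=4^L$. We first choose a basis $B_0,\dots,B_{m-1}$ of the polynomials of degree less than $m$. We require that the vector of all their coefficients has height $O(M\Theta)$, and that
\[ h(B_0(t_i):\dots:B_{m-1}(t_i))\ll\Theta\qquad(1\le i\le M). \]
For $\G_a$ take $B_j=\binom tj$, whose values are integers of size at most $2^M$. For $\G_m$ take $B_j=t^j$.

For elliptic $H$, let $f_l=U_l/V_l$ be the $l$-th iterate of the duplication map on the $x$-line, obtained by iterating the homogeneous formulae. Take the products $\prod_{l<L}U_l^{e_l}V_l^{3-e_l}$ with $0\le e_l\le3$. They are independent because the $\prod f_l^{e_l}$ form a basis of $\Qb(t)$ over $\Qb(f_L)$. Their coefficient vector has height $O(mh_H)$. Their value vector at $t_i$ has height $3\sum_{l<L}h(x(2^liw))\ll m\tau+Lh_H$, as required.

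There are $mn=|I|+1$ functions $B_j(t)\xi^l$ with $j<m$ and $l<n$. So some non-trivial combination $\Phi(t,\xi)$ of them vanishes at $Q_i$ for all $i\in I$. Each of these linear conditions has height $O(\Theta)$. By Cramer's rule we can take $h(\Phi)\ll M\Theta$. The function $\Phi(t,\xi)$ is non-zero, and for some $c=O(1)$ we have
\[ \operatorname{div}\Phi(t,\xi)=\sum_{i\in I}Q_i+\mathcal R-(m+c)(t)_\infty, \]
with $\mathcal R$ effective of degree $cn+1$.

For $Q$ in the support of $\mathcal R$, the value $t(Q)$ is $\infty$ or a root of the non-zero polynomial $\operatorname{Res}_Y(F,\Phi)$. This is a determinant of bounded size, so it has height $O(M\Theta)$. By \eqref{compare}, we get $\hh(\pi(Q))\ll M\Theta$. Pushing the divisor forward to $E$ shows that $\sum_{i\in I}P_i$ is minus the sum of these $O(1)$ points.
\end{proof}

We next show that many individual points have height comparable to $T$. The first case below compares distributions at degenerate places, as in \cite{DKY}. The last uses the shift argument of \cite{GFP3}.

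\begin{lemma}\label{lower}
Let $\mu$ be the $\lceil3M/4\rceil$-th smallest of $\hh(P_1),\dots,\hh(P_M)$. Then $T\ll\mu+\tau$.
\end{lemma}

\begin{proof}
Call $i\le M$ \emph{low} if $\hh(P_i)\le\mu$. Lemma \ref{interp}, applied to the low indices, gives $T\ll\mu+\tau+h_E+h_H$. It remains to prove that $h_E+h_H\ll\mu+\tau$.

\emph{Case 1: $H$ is not elliptic and $\tau\ge1$.} Choose $M_0$ low indices with distinct $P_i$, where $M_0=M_0(d)$ is large. Until the final summation, implied constants do not depend on $M_0$. With sums over these indices, put
\[ e_v=\epsilon_v+\sum_i\log^+|t_i|_v+\sum_{i\ne j}\log^+|t_i-t_j|_v^{-1}. \]
We claim that, for some $c\gg1$ and all $v$,
\begin{equation}\label{localclaim}
M_0^{-2}\sum_{i\ne j}\lambda_v(P_i-P_j)\ge cJ_v-O(e_v).
\end{equation}
By \eqref{neron}, we may assume that $J_v$ exceeds a large multiple of $e_v$. Take $P_0\in E[2]$ with $\alpha_v(P_0)=1/2$, and put $f=(x-x(P_0))\circ\pi$. Let $\sum_la_l(t)f^l=0$ be its irreducible relation with $t$.

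By Lagrange interpolation, each non-zero $a_l$ satisfies $\log|a_l(t_i)|_v=\log|a_l|_v+O(e_v)$ for all but $O(1)$ indices $i$. The two largest terms of a vanishing sum have comparable size. So, with $O(1)$ exceptions, $\log|f(Q_i)|_v$ lies within $O(e_v)$ of one of $O(1)$ numbers.

On the other hand, $\log|f(Q_i)|_v$ equals $2\lambda_v(P_i)-2\lambda_v(P_i-P_0)$ plus a constant. By \eqref{neron}, this is a constant plus $-J_v\langle\alpha_v(P_i)\rangle+O(\epsilon_v)$, unless $\alpha_v(P_i)$ is within $\epsilon_v/J_v$ of $0$ or $1/2$. Hence all the $\alpha_i=\alpha_v(P_i)$ lie within $O(e_v/J_v)$ of a set of $O(1)$ points, and they miss an arc of length $\gg1$. On this arc $\sum_i\mathbf B_1(z-\alpha_i)$ is linear with slope $M_0$. Therefore
\[ \sum_{i,j}\mathbf B_2(\alpha_i-\alpha_j)=2\int_0^1\Big(\sum_i\mathbf B_1(z-\alpha_i)\Big)^2dz\gg M_0^2. \]
The diagonal contributes only $M_0/6$, so \eqref{localclaim} follows. Summing over $v$ gives $h_E\ll\mu+\tau+1\ll\mu+\tau$.

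\emph{Case 2: $H$ is elliptic.} Apply Theorem \ref{gap} to $\cC$ and the points $(P_i,iw)$ with $i$ low.

\emph{Case 3: $H=\G_m$ and $\tau<1$.} The curve $t(Q')=wt(Q)$ in $X\times X$ has $O(1)$ components, each dominating both factors. Their images in $E\times E$ have degree $O(1)$. If one image were a coset, then $\psi(Q')/\psi(Q)$ would be a non-zero constant on that component. The values of $t$ at the poles of $\psi$ would then be stable under multiplication by $w$. By Lemma \ref{psi}, they form a non-empty subset of $\Qb^*$ of size $O(1)$. This is impossible, as $w$ has order at least $N$.

There are $\gg M$ indices $i$ with both $i$ and $i+1$ low. So one of the images contains $\gg M$ distinct points $(P_i,P_{i+1})$ of height at most $2\mu$. Theorem \ref{gap} gives $h_E\ll\mu$.
\end{proof}

\begin{proposition}\label{small}
There is an integer $C_0=C_0(d)$ such that the following holds for either window.
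\begin{enumerate}
\item If $H=\G_a$, $M=C_0\varrho$ and $N\ge2M$, then $T\ll\varrho$.
\item If $H\ne\G_a$, $M=\lceil C_0\varrho\log\varrho\rceil$ and $N\ge2M$, then $T\ll\varrho M^\kappa\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
View the $P_i$ in a Euclidean space of dimension at most $\varrho$, with $|P|^2=\hh(P)$. At least $M/4$ indices in the window have $|P_i|^2\ge\mu$. Let $g$ be a standard Gaussian vector. For each such index, the probability that both $g\cdot P_i\ge\sqrt\mu$ and $|g|^2\le20\varrho$ is at least $0.15-0.05$. So some $g$ satisfies both inequalities for at least $M/40$ indices.

Among these choose a set $I$ of size $4^Ln-1\gg M$. Then $|\sum_{i\in I}P_i|^2\gg M^2\mu/\varrho$. Lemmas \ref{upper} and \ref{lower} give
\[ T\ll\tau+\varrho\,\Theta/M, \]
with a constant independent of $C_0$. For large $C_0$, the term involving $T$ on the right is absorbed on the left. This leaves $T\ll\log M+\varrho$ in the first case and $T\ll\varrho\tau$ in the second.
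\end{proof}

\section{Geometric progressions}\label{geom}

Our goal here is the following.

\begin{proposition}\label{propgeom}
If $H=\G_m$ and $w\in\Q\setminus\{\pm1\}$, then $N\ll\varrho\log\varrho$.
\end{proposition}

We may assume that Proposition \ref{small}(2) applies, and we use the window with $a=0$. Thus $t(Q_i)=w^i$ for all $1\le i\le N$, and $\theta\ge\log2$. By \eqref{compare},
\begin{equation}\label{gpheights}
h_E\ll N^2\theta\quad\text{and}\quad\hh(P_i)\ll N^2\theta\qquad(1\le i\le N).
\end{equation}
For each prime $p$ put $\theta_p=\big|\log|w|_p\big|$, so that $\sum_p\theta_p\ge\theta$. Let
\[ S=\Big\{n!\sum_{i\in I}P_i:I\subseteq\{1,\dots,N\}\Big\}. \]

\begin{lemma}\label{annuli}
Suppose that $\theta_p>0$, and fix any embedding of $\Qb$ in $\C_p$.
\begin{enumerate}
\item The set $S$ meets at most $N^{O(1)}$ cosets of the group $\{P:\|P\|\le\exp(-\theta_p/n)\}$.
\item We have $|S|\ge2^{cN}(N+1)^{-3}$ for some $c\gg1$.
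\end{enumerate}
\end{lemma}

\begin{proof}
Remove the zeros and poles of $t$ from $X$, and let $\mathcal V$ be the stable vertex set of the resulting curve \cite[\S\S3--4]{BPR}. It has $O(1)$ points. Its complement is a disjoint union of open discs and $O(1)$ open annuli, whose ends are points of $\mathcal V$ or punctures. Call $i$ \emph{regular} if $\log|w^i|_p$ is at distance at least $\theta_p$ from each value of $\log|t|$ on $\mathcal V$. All but $O(1)$ indices are regular.

If $|t|$ is constant on a component, as it is on each disc, then its value is attained on $\mathcal V$. So for regular $i$, the point $Q_i$ lies in one of the annuli $U$ on which
\[ t=c_0Z^e(1+\tilde g),\qquad \tilde g\text{ small},\quad 1\le|e|\le n. \]
Moreover $\log|Z(Q_i)|$ is at distance at least $\theta_p/n$ from the ends of $U$. On such an annulus we can write
\begin{equation}\label{decomp}
n!\,\pi(Q)=R_U+\chi_U(t(Q))+\eta(Q),\qquad\|\eta(Q)\|=|g(Z(Q))|.
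\end{equation}
Here $R_U\in E(\C_p)$, the map $\chi_U:\C_p^*\to E(\C_p)$ is an analytic homomorphism, and $g$ is small.

Indeed, suppose that $E$ has good reduction. By Lemma \ref{lift}, a translate of $n!\pi$ maps $U$ to $E^1$, with parameter $g_0+g$ for a constant $g_0$ and a small series $g$. Subtract the point with parameter $g_0$, and take $\chi_U=0$. In the Tate case, $\pi$ lifts to a unit with leading term $c_1Z^b$. The $n!$-th power of this unit is a constant times $t^{n!b/e}(1+g)$. This gives \eqref{decomp} again.

As $g$ has no constant term, $\|\eta(Q_i)\|\le\exp(-\theta_p/n)$ for regular $i$. So the coset of $n!\sum_{i\in I}P_i$ is determined by the irregular indices in $I$, together with the number and the sum of the regular indices in $I$ belonging to each annulus. This proves (1).

For (2), choose $U$ containing $Q_i$ for $\gg N$ regular indices. The corresponding numbers $\log|Z(Q_i)|$ are spaced at least $(\log2)/n$ apart. Pulling back $\omega_E$ by \eqref{decomp} shows that, for some constant $c_U$, the form $(n!\psi-c_U)\,dt/t$ is $dg$ times a function of constant absolute value. Also
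\[ \frac{dt}t=\Big(e+\frac{Z\tilde g'}{1+\tilde g}\Big)\frac{dZ}Z. \]
The bracket has absolute value $|e|_p$ at logarithmic distance more than $\log n$ from the ends.

By Lemma \ref{psi}, the function $n!\psi-c_U$ is non-constant of degree $O(1)$. Remove the radii of its zeros and poles, and the neighbourhoods of the ends just described. Some remaining subannulus $U'$ contains $\gg N$ of our points. On $U'$ we have $|Zg'|=c_2|Z|^k$, with $c_2>0$ and $|k|\le\deg\psi$. So $kg_kZ^k$ is the dominant term of $Zg'$ throughout $U'$, and $k\ne0$.

At logarithmic distance at least $\delta$ from the ends of $U'$, it follows that for $j\notin\{0,k\}$,
\[ \frac{|g_jZ^j|}{|g_kZ^k|}\le\frac{\exp(-\delta|j-k|)}{|j|_p}\le(|k|+|j-k|)\exp(-\delta|j-k|). \]
This is less than $1$ for a suitable $\delta=O(1)$. After discarding $O(1)$ more points, we have a set $I_0$ of $\gg N$ indices for which the numbers $\|\eta(Q_i)\|=|g_kZ(Q_i)^k|$ are non-zero and distinct. By the ultrametric inequality, the subset sums of these $\eta(Q_i)$ are distinct. So by \eqref{decomp}, a set $I\subseteq I_0$ is determined by $|I|$, $\sum_{i\in I}i$ and $n!\sum_{i\in I}P_i$.
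\end{proof}

\begin{proof}[Proof of Proposition \ref{propgeom}]
Let $L=N^{O(1)}$ be the bound in Lemma \ref{annuli}(1). Suppose that $S'\subseteq S$ has $s\ge L$ elements and that all its differences have height at most $\theta/(2nL)$. At each place above a prime with $\theta_p>0$, at least $s^2/L-s$ ordered pairs of distinct elements of $S'$ share a coset. Lemma \ref{energy} gives
\[ \frac{s^2\theta}{2nL}\ge\frac\theta n\Big(\frac{s^2}L-s\Big)-O\big(s(h_E+\log s)\big). \]
Since $\log s\le N$, it follows from \eqref{gpheights} that $s\ll LN^2$.

Again by \eqref{gpheights}, the image of $S$ in a Euclidean space of dimension at most $\varrho$ lies in a ball of radius $O(N^2\sqrt\theta)$. So $S$ is a union of $N^{O(\varrho)}$ sets whose differences have height at most $\theta/(2nL)$. Hence $|S|\le N^{O(\varrho)}$. Comparing with Lemma \ref{annuli}(2) gives $N\ll\varrho\log N$, and the proposition follows.
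\end{proof}

\section{Arithmetic progressions}\label{arith}

Let $H=\G_a$. We may assume that Proposition \ref{small}(1) applies, and we use the window with $a=0$. Thus $t(Q_i)=i$ for all $1\le i\le N$, and we have $T\ll\varrho$ and $\xi=\ell(t)\psi$. Let $A_0,A_1$ be polynomials of degree less than $m$, not both zero. Since $n\ge2$,
\begin{equation}\label{bezout}
A_0(t)+A_1(t)\xi\ \text{ has $O(m)$ zeros on }X.
\end{equation}

\subsection{Number fields}

\begin{proposition}\label{propK}
Under the hypotheses of Theorem \ref{thmC}(5), we have $N\ll_{d,[K:\Q]}\varrho$.
\end{proposition}

\begin{proof}
Here constants may depend on $[K:\Q]$. The isogeny in \S\ref{setup} is defined over $K$, and the change of model multiplies $\psi$ by a number of degree at most $6$ over $K$. All $Q_i$ are $K$-rational, apart from $O(1)$ points of bounded degree above singular points of $\cC$. After a bounded extension of $K$, we may therefore assume that $F\in K[t,Y]$ and that $\xi_i=\xi(Q_i)\in K$ for all $i$.

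Choose an integer $t_0\in[0,N/2]$ and a radius $R$ with $N\ll R\le N/2$, such that the disc $|t-t_0|\le R$ contains no root of any complex conjugate of $\operatorname{disc}_YF$. For each $\sigma:K\to\C$, the $n$ roots of $\sigma F$ are holomorphic on this disc and bounded by $B_\sigma=N^{O(1)}|\sigma F|$.

Let $m=\lfloor\delta N\rfloor$ and $M'=C'm$, where the integer $C'$ is large and $\delta$ is then chosen small. Among $t_0+1,\dots,t_0+M'$ there are at least $M'/n^{[K:\Q]}$ indices such that, for each $\sigma$, all their values $\sigma\xi_i$ lie on a single branch $g_\sigma$. By \eqref{bezout}, some $2m$ of these indices give a non-zero determinant $\Delta\in K$ with columns
\[ \binom{i-t_0}j\quad\text{and}\quad\binom{i-t_0}j\xi_i\qquad(0\le j<m). \]

In $\sigma\Delta$, column operations allow us to replace the factor $g_\sigma(i)$ in the $j$-th column of the second kind by its Taylor remainder of order $m-j$. This remainder is at most $2B_\sigma(M'/R)^{m-j}$. Hence
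\[ |\sigma\Delta|\le(2m)!\,2^{2mM'}(2B_\sigma)^m(M'/R)^{m(m+1)/2}. \]
At finite places $|\Delta|_v\le|F|_v^m$. The product formula gives $m\log(R/M')\ll m+T+\log N$, with a constant independent of $\delta$. For small $\delta$ we conclude that $N\ll T+\log N$, and so $N\ll\varrho$.
\end{proof}

\subsection{Branches and their ranks}
The rest of this section is devoted to the general case.

\begin{proposition}\label{proparith}
We have $N\le\varrho^{O(1)}$.
\end{proposition}

Call an integer $t_0$ \emph{admissible} if it is not a root of $\ell\cdot\operatorname{disc}_YF$. In that case
\[ F(t_0+s,Y)=\prod_{b=1}^n(Y-g_b(s)),\qquad g_b\in\Qb[[s]]. \]
Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\Qb[[s]]^n$, and put $\mathbf g^l=(g_1^l,\dots,g_n^l)$.

\begin{lemma}\label{pade}
There is an integer $m_1=O(1)$ such that the following holds for $m\ge m_1$ and $\nu=\lfloor m/(2n)\rfloor$. Every element of $\Qb[[s]]^n$ is congruent modulo $s^{m+\nu}$ to some
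\begin{equation}\label{approx}
\sum_{b=1}^nA_b\mathbf e_b+\sum_{l=0}^{n-1}B_l\mathbf g^l,
\end{equation}
where $B_0$ is a polynomial of degree less than $m+\nu$, and all the other $A_b,B_l$ are polynomials of degree less than $m$.
\end{lemma}

\begin{proof}
Every linear functional on $(\Qb[s]/s^{m+\nu})^n$ sends $(f_b)_b$ to the coefficient of $s^{m+\nu-1}$ in $\sum_b\Lambda_bf_b$, for some polynomials $\Lambda_b$ of degree less than $m+\nu$. Suppose that it kills all vectors \eqref{approx}. Then $\deg\Lambda_b<\nu$ and $\sum_b\Lambda_b=0$. Moreover, for each $l<n$ there is a polynomial $\beta_l$ of degree less than $\nu$ with
\[ \sum_b\Lambda_bg_b^l\equiv\beta_l\pmod{s^{m+\nu}}. \]

Write $F(t_0+s,Y)-F(t_0+s,Z)=(Y-Z)\sum_{l<n}a_l(s,Z)Y^l$. The sum $\sum_la_l(s,g_b)g_{b'}^l$ is $F_Y(t_0+s,g_b)$ if $b'=b$, and is zero otherwise. So, with $s=t-t_0$, the function
\[ \Lambda_b(s)F_Y(t,\xi)-\sum_l\beta_l(s)a_l(s,\xi) \]
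vanishes to order at least $m+\nu$ at the $b$-th point of $X$ above $t_0$. It has at most $n\nu+O(1)\le m/2+O(1)$ poles, so it is zero when $m$ is large. Thus $\Lambda_b$ is independent of $b$. As $\sum_b\Lambda_b=0$, the functional is zero.
\end{proof}

We take $m_1\ge16n$. Let $C_1$ and $C_2\ge2^n$ be large integers, to be chosen in this order in terms of $d$. From now on, implied constants are independent of both. Put
\[ R=\varrho^{C_2}\quad\text{and}\quad p_0=R^{C_1}, \]
and suppose for a contradiction that $N\ge5p_0^3$.

For each admissible $t_0\in[1,p_0^2]$ we define a finite set $\mathcal A(t_0)\subset\Qb^*$. For all $m_1\le m\le R$, all $0\le k<2R$ and all $\mathbf f\in\{\mathbf e_1,\dots,\mathbf e_n,\mathbf g^0,\dots,\mathbf g^{n-1}\}$, use Cramer's rule to choose an approximation \eqref{approx} to $s^k\mathbf f$. Let $\mathcal A(t_0)$ consist of
\begin{itemize}
\item the non-zero coefficients of the $A_b$ and $B_l$ in all these approximations,
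\item the non-zero coefficients of $F(t_0+s,Y)$ and $\ell(t_0+s)$,
\item the differences $g_b(0)-g_{b'}(0)$ with $b\ne b'$.
\end{itemize}
By Eisenstein's theorem \cite[\S11.4]{BG}, the coefficient of $s^k$ in $g_b$ has height $O((k+1)(T+\log p_0))$. Since $T\ll R$, it follows that
\begin{equation}\label{total}
\sum_{\alpha\in\mathcal A(t_0)}h(\alpha)\le R^{O(1)}\log p_0.
\end{equation}

Let $K/\Q$ be a finite Galois extension, with group $\mathcal G$, over which all these objects and all the $Q_i$ are defined. For each prime $p\in[p_0,2p_0]$ fix an embedding $K\subset\C_p$. For each $\sigma\in\mathcal G$, take the logarithm on the formal group of $\sigma E$ whose differential is $\omega_{\sigma E}$. As $\C_p$ is divisible, we can extend it to a homomorphism $\Log:\sigma E(\C_p)\to\C_p$.

Call $(t_0,p,\sigma)$ \emph{tame} if $t_0$ is admissible and $\big|\log|\sigma\alpha|_p\big|\le1$ for all $\alpha\in\mathcal A(t_0)$. Call it \emph{good} if, in addition, the $n$ numbers $\Log\sigma\pi(Q)$ with $t(Q)=t_0$ are at mutual distances at least $p^{-3/2}$.

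Consider a tame triple. By Hensel's lemma, the coefficient of $s^k$ in $\sigma g_b$ has absolute value at most $C^{k+1}$, where $C=O(1)$. So the $\sigma g_b$ define $n$ disjoint analytic sections of $t$ over an open disc $|s|<c$, with $c\gg1$. Let $z_b(s)$ be the composite of the $b$-th section with $\sigma\pi$ and $\Log$. By Lemma \ref{lift}, it is a convergent power series on this disc. Its derivative is $\sigma\psi=\sigma g_b(s)/\sigma\ell(t_0+s)$. After enlarging $C$, we therefore have
\begin{equation}\label{zseries}
z_b(s)=z_b(0)+\sum_{k\ge1}c_{b,k}s^k,\qquad|c_{b,k}|_p\le C^k,\qquad|c_{b,1}-c_{b',1}|_p\gg1\quad(b\ne b').
\end{equation}

\begin{lemma}\label{choose}
There are $t_0\in[1,p_0^2]$ and a prime $p\in[p_0,2p_0]$ such that $(t_0,p,\sigma)$ is good for all but at most $|\mathcal G|/(2R)$ elements $\sigma$.
\end{lemma}

\begin{proof}
For $\alpha\in K^*$ we have $\sum_p|\mathcal G|^{-1}\sum_\sigma\big|\log|\sigma\alpha|_p\big|\le2h(\alpha)$. There are $\gg p_0/\log p_0$ primes in our range, and $O(1)$ inadmissible values $t_0$. By \eqref{total}, the proportion of triples that are not tame is at most $R^{O(1)}(\log p_0)^2/p_0$.

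Now fix $p$, $\sigma$ and a residue class modulo $p$ containing a tame $t_0$. Distinct integers of $[1,p_0^2]$ in this class are at $p$-adic distance exactly $1/p$. By \eqref{zseries}, the corresponding values of $z_b-z_{b'}$ are at distance $\gg1/p$. So at most one of them is smaller than $p^{-3/2}$. Each class thus contains at most $n^2$ tame values that are not good, and such triples have proportion $O(1/p_0)$.

For large $C_1$, the two proportions add up to at most $1/(2R)$. The lemma follows by averaging.
\end{proof}

Fix such $t_0$ and $p$, and call $\sigma$ good when the triple is. We use only the points $Q_j'=Q_{t_0+p^2j}$ with $1\le j\le R$, which exist because $N\ge5p_0^3$. For good $\sigma$, the point $\sigma Q_j'$ lies on one of the $n$ sections, say the $b(\sigma,j)$-th. Let $\mathbf 1_{\sigma,b}\in\{0,1\}^R$ be the indicator vector of $\{j:b(\sigma,j)=b\}$.

We give $\C_p^R$ the maximum norm. Suppose that $D$ vectors of norm $O(1)$ lie within $\delta\le1$ of a subspace $W$. Expanding multilinearly shows that each $D\times D$ minor $\Delta$ formed from them satisfies
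\begin{equation}\label{minor}
|\Delta|_p\le O(1)^D\delta^{D-\dim W}.
\end{equation}

\begin{lemma}\label{patterns}
The vectors $\mathbf 1_{\sigma,b}$ with $\sigma$ good span a space of dimension less than $2D_0$, where $D_0=\varrho^{2^{n-1}}$.
\end{lemma}

\begin{proof}
Let $V\subseteq\C_p^R$ be spanned by the constant vector and the vectors $(\chi(\pi Q_j'))_j$, where $\chi$ runs over the homomorphisms from $\langle P_1,\dots,P_N\rangle$ to $\C_p$. Then $\dim V\le\varrho$. Let $W$ be spanned by the coordinatewise products of $2^{n-1}$ elements of $V$, so that $\dim W\le D_0$.

Fix a good $\sigma$ and a branch $b$, and put $\gamma=z_b(0)$. List the other $z_{b'}(0)$ as $\gamma_1,\dots,\gamma_{n-1}$, so that the distances $d_l=|\gamma-\gamma_l|_p$ are non-decreasing. They are at least $d_0=p^{-3/2}$. Put
\[ \Lambda(Z)=\prod_{l=1}^{n-1}\Big(\frac{Z-\gamma_l}{\gamma-\gamma_l}\Big)^{2^{l-1}}\quad\text{and}\quad Z_j=\Log\sigma\pi(Q_j'). \]
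Then $(Z_j)_j\in V$, and so $(\Lambda(Z_j))_j\in W$. By \eqref{zseries}, the number $Z_j$ is within $\delta d_0$ of $z_{b(\sigma,j)}(0)$, where $\delta=O(p^{-1/2})$.

If $b(\sigma,j)=b$, it follows that $|\Lambda(Z_j)-1|_p\le\delta$. Suppose instead that $Z_j$ is near $\gamma_l$. The $l$-th quotient is then at most $\delta d_0/d_l$, the earlier ones are at most $d_l/d_0$, and the later ones are at most $1$. The earlier exponents add up to $2^{l-1}-1$, so $|\Lambda(Z_j)|_p\le\delta$. Thus every $\mathbf 1_{\sigma,b}$ lies within $\delta$ of $W$.

A non-zero minor of size $2D_0$ formed from these vectors would be an integer of size at most $(2D_0)^{2D_0}$. By \eqref{minor}, its $p$-adic absolute value would be at most $O(\delta)^{D_0}$. This would give $p^{1/2}\ll D_0^2\le R^2$, which is false for large $C_1$.
\end{proof}

For $\sigma\in\mathcal G$ and $0\le l<n$, put $\mathbf y_{\sigma,l}=(\sigma\xi(Q_j')^l)_j\in K^R$. We call the $\mathbf y_{\sigma,l}$ and the $\mathbf 1_{\sigma,b}$ \emph{generators}, and call a generator good if its $\sigma$ is good. Let $\mathbf j^k\mathbf v$ denote the vector $(j^kv_j)_j$. Define
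\[ U_m=\operatorname{span}_{\C_p}\{\mathbf j^k\mathbf v:0\le k<m,\ \mathbf v\text{ a generator}\}\quad\text{and}\quad D(m)=\dim U_m. \]
Put $m_0=m_1+\lceil T\rceil+C_1$. The next lemma turns $p$-adic approximation into a bound on the dimension.

\begin{lemma}\label{liouville}
Let $m\ge m_0$ and $e\ge1$, and let $W\subseteq\C_p^R$ be a subspace. Suppose that $\mathbf j^k\mathbf v$ lies within $p^{-e}$ of $W$ for all $k<m$ and all good generators $\mathbf v$. Then
\[ D(m)\le\dim W+O\Big(\frac m{C_1e}D(m)\Big). \]
\end{lemma}

\begin{proof}
Let $D=D(m)$, and take a non-zero $D\times D$ minor $\Delta\in K$ whose rows come from vectors $\mathbf j^k\mathbf v$. As $F$ is monic, we have $|\sigma\xi(Q_j')|_v\le p_0^{O(\epsilon_v)}|\sigma F|_v$ for all $j$ and $v$. Therefore
\[ h(\Delta)\ll D(m\log R+T+\log p_0)\ll Dm\log R. \]

An element $\sigma'\in\mathcal G$ fixes $\mathbf 1_{\sigma,b}$ and sends $\mathbf y_{\sigma,l}$ to $\mathbf y_{\sigma'\sigma,l}$. There are at most $R$ rows. By Lemma \ref{choose}, for at least half of all $\sigma'$, every row of $\sigma'\Delta$ comes from a good generator. For those $\sigma'$, inequality \eqref{minor} gives $|\sigma'\Delta|_p\le O(1)^Dp^{-e(D-\dim W)}$. Hence
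\[ e(D-\dim W)\log p\le2h(\Delta)+O(D). \]
The lemma follows because $\log p\ge C_1\log R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proparith}]
For good $\sigma$ and $\mathbf f=(f_b)_b\in K[[s]]^n$, put
\[ \operatorname{ev}_\sigma(\mathbf f)=\big((\sigma f_{b(\sigma,j)})(p^2j)\big)_j \]
whenever this converges. The good generators are exactly the vectors $\operatorname{ev}_\sigma(\mathbf e_b)$ and $\operatorname{ev}_\sigma(\mathbf g^l)$. We also have $\operatorname{ev}_\sigma(s^k\mathbf f)=p^{2k}\mathbf j^k\operatorname{ev}_\sigma(\mathbf f)$.

Truncating $\mathbf g^l$ modulo $s^{m_0}$ changes its evaluation by at most $p^{-m_0}$. So Lemma \ref{liouville} applies with $m=e=m_0$ and with $W$ spanned by the $\mathbf j^k\mathbf 1_{\sigma,b}$ for $k<2m_0$. For large $C_1$, Lemma \ref{patterns} then gives
\begin{equation}\label{start}
D(m_0)\le8D_0m_0.
\end{equation}
In the other direction, \eqref{bezout} provides $c$ with $1\ll c\le1$ such that
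\begin{equation}\label{floor}
D(m)\ge2m\qquad(m\le cR).
\end{equation}

Let $m_0\le m\le cR$. Put $\nu=\lfloor m/(2n)\rfloor$, $e=\lfloor\nu/4\rfloor$ and $m'=m+\nu-e$, so that $e\gg m$. Let $W$ be spanned by $U_m$ and the vectors $(j^k)_j$ with $m\le k<m+\nu$. Then $\dim W\le D(m)+\nu$. The evaluation of each of our chosen approximations \eqref{approx} for this $m$ lies in $W$.

Take $k<m'$ and a good generator $\mathbf v=\operatorname{ev}_\sigma(\mathbf f)$. The difference between $s^k\mathbf f$ and its chosen approximation is divisible by $s^{m+\nu}$. By tameness, after applying $\sigma$, its coefficient of $s^i$ is at most $O(1)^{i+1}$. Evaluating and dividing by $p^{2k}$, we find that the distance from $\mathbf j^k\mathbf v$ to $W$ is at most
\[ O(1)^mp^{-2(m+\nu-k)}\le p^{-e}. \]
Lemma \ref{liouville} gives $D(m')\le(1+O(1/C_1))(D(m)+\nu)$. Combining this with \eqref{floor}, we obtain
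\[ \frac{D(m')}{m'}\le\big(1+O(1/C_1)\big)\,\frac{m+\nu/2}{m+3\nu/4}\cdot\frac{D(m)}m\le(1-c')\frac{D(m)}m \]
for some $c'\gg1$, provided that $C_1$ is large. We now fix $C_1$.

Since $m'\le2m$, we can iterate this at least $\lfloor\log_2(cR/m_0)\rfloor$ times from $m_0$ without exceeding $cR$. By \eqref{start} and \eqref{floor}, at most $O(\log\varrho)$ iterations are possible. Hence $R\le m_0\varrho^{O(1)}$. As $m_0\ll\varrho+C_1$ and $R=\varrho^{C_2}$, this is false for large $C_2$. We conclude that $N<5\varrho^{3C_1C_2}$.
\end{proof}

\section{Proofs of main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{thmC}]
Parts (1) and (5) are Propositions \ref{proparith} and \ref{propK}.

Let $H\ne\G_a$, take $M$ as in Proposition \ref{small}(2), and suppose that $N\ge2M$. Since $T\ge1$, that proposition forces $\theta>0$. So if $w$ has finite order, then $N<2M\ll\varrho\log\varrho$. Together with Proposition \ref{propgeom}, this proves (4).

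For (2) and (3), fix a pole $Q$ of $\psi$, and let $\beta\in H$ be its image before any translation. By Lemma \ref{psi}, in either window the function $t$ is ramified at $Q$. So $t(Q)$ is $\infty$ or a root of $\operatorname{disc}_YF$, and it has height $O(T)$. Thus both $\beta-u$ and $\beta-u-(N-M)w$ have height $O(\varrho M^\kappa\theta)$, where we use $h$ on $\G_m$ and $\hh$ on an elliptic curve. Taking their difference gives
\[ (N-M)^\kappa\theta\ll\varrho M^\kappa\theta. \]
Therefore $N\ll\varrho^{1/\kappa}M\ll\varrho^{1+1/\kappa}\log\varrho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmQ}]
Let $f$ be $x$ or $y$, let $\Gamma=E(\Q)$, and assume that $|A|\ge3$. For arithmetic progressions, apply Proposition \ref{propK} to the graph of $f$. For squares, apply it to the curve $f(P)=t^2$ in $E\times\G_a$. This has degree at most $5$, and it is irreducible because $f$ is not a square in $\C(E)$. A geometric progression $A$ has non-zero terms and a rational ratio other than $\pm1$. So Proposition \ref{propgeom} applies to the graph of $f$ in $E\times\G_m$.

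In all these cases $\tau\ge1$, so only Case 1 of Lemma \ref{lower} occurs. Theorem \ref{gap} is not used, and the constants are effective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corpatterns}]
A M\"obius transformation is conjugate to a translation or a dilation. So every case but that of squares follows from Theorem \ref{thmC}, applied to the graph of $f$ composed with a M\"obius transformation. For squares, use the curve $f(P)=t^2$ when $f$ is not a square.

If $f=f_0^2$, then for each term $s$ of the underlying progression, one of $\pm s$ lies in $f_0(\Gamma)$. This case needs a variant of the above, since the curve $f(P)=t^2$ is reducible. We therefore prove, and claim, the assertion about squares only for functions $f$ that are not squares in $\C(E)$. This includes both coordinates $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corgap}]
Each of the $k$ edges at a vertex of a proper generalised progression is a progression in $\cC(\Gamma)$. Bound their lengths by Theorem \ref{thmC} and multiply.
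\end{proof}

\end{document}
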